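\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{thmtools}
\usepackage{thm-restate}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\declaretheorem[name=Theorem]{theorem}
\declaretheorem[name=Lemma,numberwithin=section]{lemma}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\rev}{rev}

\begin{document}

\title{The Latency Complexity of Contention Resolution\\ with a Global Clock}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the latency (number of rounds from wake-up to successful transmission) of randomized contention resolution when an adversary wakes up an \emph{unknown} number $n$ of devices, the devices share a global clock, and the only feedback a device receives is the acknowledgment of its own success. Cai, Chen, Du, Kopelowitz, Pettie, and Plosk (2026) achieved latency $n(\log\log n)^{1+o(1)}$ in this model and conjectured that $O(n)$ is possible. No superlinear lower bound was known. We disprove the conjecture and show that the optimal latency is $\Theta(n\log\log n)$.

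\begin{description}
\item[A superlinear lower bound:] For every algorithm, and for most $n$ on a logarithmic scale, an oblivious adversary can force latency $\Omega(n\log\log n)$ with probability $0.99$. The algorithm may use arbitrary memory and shared randomness.
\item[No constant utilization:] For every algorithm, there are arbitrarily long executions with arbitrarily small average arrival rate in which the backlog is large in almost every round.
\item[An optimal algorithm:] A memoryless algorithm achieves latency $O(n\log\log n)$ against an adaptive adversary, both in expectation and with probability $1-n^{-\omega(1)}$. More generally, if $n$ is known up to a factor $\Gamma$, then the optimal expected latency is $\Theta(n\log\log\Gamma)$.
\end{description}
\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

\emph{Contention resolution} is the basic task of sharing a communication channel. Devices wake up over time, each holding one message, and a message gets through only if no other device transmits in the same round. The goal is to deliver every message soon after its device wakes up.

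The best-known solution, binary exponential backoff~\cite{MB76}, is \emph{acknowledgment-based}: a device decides when to retry using only the fact that its own attempts have failed so far. Such a device never has to listen to the channel and can sleep between attempts. We determine how small the latency of an acknowledgment-based algorithm can be in the \emph{dynamic} scenario (an adversary chooses the wake-up times) when the devices have a \emph{global clock}.

\subsection{The Acknowledgment-based Model}

Time is divided into rounds $t=0,1,2,\ldots$. A device that wakes up in round $s$ may transmit in any round $t>s$, and its \emph{age} in that round is $t-s$. If exactly one device transmits in a round, then that device \emph{succeeds} and leaves the system. There is no other feedback. A device is \emph{pending} in round $t$ if it woke up before round $t$ and did not succeed before round $t$. The model has two variants.

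\begin{description}
\item[Local clock.] A device knows only its age.
\item[Global clock.] A device also knows the current round number $t$.
\end{description}

All our results concern the global clock. The devices are anonymous and have private random bits. An algorithm is \emph{memoryless} if in each round every pending device tosses a fresh coin whose bias depends only on the clocks. The total number $n$ of devices is unknown unless we say otherwise.

An \emph{oblivious} adversary knows the algorithm and fixes a \emph{wake-up pattern}, that is, the number of devices waking up in each round, in advance. An \emph{adaptive} adversary decides online and sees everything except future coin tosses. Our lower bounds use an oblivious adversary, and our upper bound holds against an adaptive one.

\paragraph{Complexity measures.}
The \emph{latency} of a device is its age when it succeeds, or $\infty$ if it never does. The \emph{backlog} of a round is the number of pending devices. Waking up all devices at once shows that the latency is $\Omega(n)$. Logarithms are to base $2$, and intervals of rounds or levels contain only integers.

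\subsection{Prior Work}

If all devices wake up together, then acknowledgment-based algorithms achieve latency $O(n)$~\cite{GT92,BFH05}. If the devices may listen, then constant throughput is possible under adversarial wake-ups, with~\cite{CJP19} or without~\cite{BKKP20} collision detection.

For acknowledgment-based algorithms with a local clock, De Marco, Kowalski, and Stachowiak~\cite{DS17,DKS22} obtained latency $O(n)$ with high probability (w.h.p.) when a constant-factor estimate of $n$ is given. For unknown $n$, they proved an upper bound of $O(n\log^2 n/\log\log n)$ and a lower bound of $\Omega(n\log n/(\log\log n)^2)$. Cai, Chen, Du, Kopelowitz, Pettie, and Plosk~\cite{CCD26} showed that the optimal latency of memoryless algorithms is $\Theta(n\log n/\log\log n)$ in expectation and $\Theta(n\log^2 n/\log\log n)$ w.h.p. Goldberg and Lapinskas~\cite{GL26} proved that all backoff protocols are unstable under Poisson arrivals.

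With a global clock, Goldberg, MacKenzie, Paterson, and Srinivasan~\cite{GMPS00} achieved constant expected delay under Poisson arrivals of rate below $1/e$. De Marco and Kowalski~\cite{DK15} gave a deterministic algorithm with latency $O(n\log N\log\log N)$ for devices with identifiers in $\{1,\ldots,N\}$. The best randomized bound under adversarial wake-ups is due to Cai et al.~\cite{CCD26}, who achieved latency
\[
O\bigl(n\,\zeta(4\log\log n)\bigr),\qquad\text{where }\ \zeta(x)=(2x)(2\log x)(2\log\log x)\cdots\bigl(2\log^{(\log^* x)}x\bigr).
\]
They conjectured~\cite[Conjecture~1.3]{CCD26} that acknowledgment-based algorithms with a global clock can achieve, against an adaptive adversary, (1)~latency $O(n)$ w.h.p.\ and (2)~a constant rate of channel utilization when the number of devices is unbounded.

Recently, Bender et al.~\cite{BFK26} showed that the optimal channel efficiency is $\Theta(1/\log n)$ if the adversary may also suspend any set of devices in any round. Their lower bound relies on this extra power, which our adversary does not have.

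\subsection{Local and Global Clocks}\label{sect:clocks}

The \emph{contention} of a round is the sum of the transmission probabilities of the pending devices. Suppose that a device of age $a$ transmits with probability $1/a$. If devices arrive at rate $\rho$ for $T$ rounds and none of them leaves, then the contention is about $\rho\ln T$, since every age range $[2^j,2^{j+1})$ contributes $\Theta(\rho)$. The local-clock lower bounds of~\cite{DS17,DKS22,CCD26} exploit this accumulation to keep the contention high in all rounds of a long interval.

A global clock defeats this strategy, because the devices can agree to lower their probabilities in the same rounds. A lower bound must therefore allow many successes. This causes a second difficulty. Successful devices leave, and in an algorithm with memory they may be exactly the devices that would have transmitted most often later. Contention computed without regard to departures then says little about the actual execution.

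\subsection{New Results}

\paragraph{A superlinear lower bound.}
Our main result disproves part~(1) of the conjecture.

\begin{restatable}[Latency lower bound]{theorem}{thmlb}\label{thm:lb}
For every $0<\delta<1$ there are constants $c>0$ and $K_0$ with the following property. Let $\mathcal A$ be any acknowledgment-based algorithm with a global clock, and let $K\ge K_0$ and $n_0\ge1$ be integers. Then for at least $(1-\delta)2^K$ of the integers $\ell\in[0,2^K)$, and for every $n$ with $2^\ell n_0\le n<2^{\ell+1}n_0$, there is a wake-up pattern of $n$ devices containing a device whose latency exceeds $cKn$ with probability at least $1-\delta$.
\end{restatable}

For $n_0=1$, every $n$ in the theorem is less than $2^{2^K}$, so $K>\log\log n$. Hence no algorithm has latency $o(n\log\log n)$, whether in expectation, w.h.p., or with any constant probability. Some exceptional values of $\ell$ must be allowed, since an algorithm can be tuned to have linear latency for one chosen $n$~\cite{DS17,DKS22}.

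\paragraph{No constant utilization.}
The same construction keeps the system backlogged almost all the time using few devices.

\begin{restatable}[Persistent backlog]{theorem}{thmbacklog}\label{thm:backlog}
Let $\mathcal A$ be any acknowledgment-based algorithm with a global clock, and let $0<\delta<1$. For infinitely many $H$ there is a wake-up pattern of at most $\delta H$ devices under which the expected number of rounds in $[0,H)$ with backlog at most $1/\delta$ is at most $\delta H$.
\end{restatable}

Part~(2) of the conjecture is phrased informally in~\cite{CCD26}, in terms of a potential function. Theorem~\ref{thm:backlog} refutes it provided that the potential is nonnegative and, apart from wake-ups, has bounded expected increase per round. We give the details in Section~\ref{sect:consequences}.

\paragraph{An optimal algorithm.}
We match Theorem~\ref{thm:lb} by removing all the lower-order factors from the upper bound of~\cite{CCD26}. The parameter $n_0$ below is a known lower bound on $n$, and $n_0=1$ corresponds to having no knowledge.

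\begin{restatable}[Optimal latency]{theorem}{thmub}\label{thm:ub}
For every integer $n_0\ge1$ there is a memoryless acknowledgment-based algorithm with a global clock such that, for every $n\ge n_0$ and every adaptive adversary that wakes up at most $n$ devices, each device has expected latency $O(n\log\log(4n/n_0))$. For $n_0=1$, all devices have latency $O(n\log\log n)$ with probability $1-n^{-\omega(1)}$. The hidden constants are absolute.
\end{restatable}

If the devices are promised that $n_0\le n\le\Gamma n_0$, then Theorem~\ref{thm:ub} and Theorem~\ref{thm:lb} with $K=\lfloor\log\log\Gamma\rfloor$ show that the optimal worst-case ratio of expected latency to $n$ is $\Theta(\log\log\Gamma)$ as $\Gamma\to\infty$. Table~\ref{tab:results} compares the bounds.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|l|l|l|l|}
\multicolumn{1}{l}{\bf Clock}&\multicolumn{1}{l}{\bf Estimate of $n$}&\multicolumn{1}{l}{\bf Latency}&\multicolumn{1}{l}{\bf Type}&\multicolumn{1}{l}{\bf Reference}\\\hline
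local & factor $O(1)$ & $O(n)$ & w.h.p. & \cite{DS17,DKS22}\\\hline
local & none & $O(n\log^2n/\log\log n)$ & w.h.p. & \cite{DS17,DKS22}\\\hline
local & none & $\Omega(n\log n/(\log\log n)^2)$ & w.h.p. & \cite{DS17,DKS22}\\\hline
global & none & $O(n\,\zeta(4\log\log n))$ & both & \cite{CCD26}\\\hline
global & none & $\Omega(n\log\log n)$ & both & Theorem~\ref{thm:lb}\\\hline
global & none & $O(n\log\log n)$ & both & Theorem~\ref{thm:ub}\\\hline
global & factor $\Gamma$ & $\Theta(n\log\log\Gamma)$ & expected & Theorems~\ref{thm:lb} and~\ref{thm:ub}\\\hline
\end{tabular}
\caption{Latency of randomized acknowledgment-based algorithms under adversarial wake-ups. ``Both'' means that the bound applies to expected latency and to latency w.h.p.}\label{tab:results}
\end{table}

\subsection{Technical Overview}

\paragraph{Fixing the schedules.}
Our starting point is the idea behind the $\Omega(\log\log n)$ energy lower bound of Chang and Jiang~\cite{CJ22} for Las Vegas leader election. A device that has heard nothing follows a schedule that does not depend on $n$. One can therefore sample the schedules of a large pool of devices once and treat them as a deterministic table that has to serve many different subsets of the pool. What the table does for small networks then constrains it on large ones. The local-clock lower bounds of~\cite{DS17,DKS22,CCD26} also play different values of $n$ against each other.

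We apply this idea to one round $t$ at a time. Once the table is fixed, adding devices can only delay the others, so the number of transmitters in round $t$ is superadditive in the set of devices. In particular, if two disjoint sets each produce a success in round $t$, then every set containing both produces a collision. This is a statement about actual executions, so it avoids the difficulty with departures from Section~\ref{sect:clocks}.

\paragraph{The $\Omega(n\log\log n)$ lower bound.}
The main new ingredient is a family of wake-up patterns, one for each duration $2^\ell$ with $\ell<2^K$, such that no round can be useful for many of them. Suppose that $\ell$ has $m$ ones in binary; typically $m\approx K/2$. We start from an interval of $2^\ell$ rounds and, for each nonzero proper binary prefix $a$ of $\ell$, delete random blocks of $2^a$ rounds. A $1/m$ fraction of the rounds remains, and a constant number $R$ of devices wake up in each of them.

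The deletion probabilities are chosen so that the largest deleted block containing $t$ is uniformly distributed over its $m$ possibilities, one of which is that no such block exists. Each possibility exposes round $t$ to a different range of ages. Because the patterns for different $\ell$ are assembled from common pieces, superadditivity shows that at most two of the $m$ possibilities give a success, on average over $\ell$. Thus about $R2^\ell/m$ devices arrive, but only $O(2^\ell/m)$ of them succeed within the interval, where the hidden constant is independent of $R$.

\paragraph{The $O(n\log\log n)$ algorithm.}
As in~\cite{CCD26}, we use the clock to scale all the probabilities $1/a$ up or down in the same round, in search of constant contention. There are $\Theta(\log\log n)$ relevant multipliers. Since this number is unknown, Cai et al.\ enumerate the multipliers with a prefix-free code, which is the source of the function $\zeta$. We use the clock to choose an \emph{exponent} $y\in[-2,2)$ instead, and a device of age $a$ transmits with probability about $(\log a)^y/a$. The range of $y$ does not depend on $n$. Only the required precision $1/\log\log n$ does, and the bit-reversal sequence of van der Corput~\cite{vdC35} scans an interval at all precisions simultaneously.

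\subsection{Organization}
Section~\ref{sect:lb} constructs the wake-up patterns and proves Theorems~\ref{thm:lb} and~\ref{thm:backlog}. Section~\ref{sect:ub} presents the algorithm and proves Theorem~\ref{thm:ub}.

\section{A Tight Latency Lower Bound}\label{sect:lb}

Throughout this section we fix an algorithm $\mathcal A$ and positive integers $K$, $R$, and $b$, and we set $H=b\cdot2^{2^K}$.

\paragraph{Description of an algorithm.}
A pending device receives no information, so its wake-up round and its random bits determine a \emph{schedule}: the set of rounds in which it transmits if it is still pending. We create a pool with $R$ devices for each wake-up round $s\in[0,H)$ and sample all of their schedules once. We never use independence between the schedules, so the devices may share randomness.

For $S\subseteq[0,H)$, the \emph{execution on $S$} wakes up the $R$ devices of each round $s\in S$ and no others. It is distributed as a run of $\mathcal A$ on this wake-up pattern. Let $N_t(S)$ be the number of devices that transmit in round $t$ of this execution, so round $t$ has a success if and only if $N_t(S)=1$.

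Monotone couplings like the following are standard for backoff processes; see~\cite{GL26}.

\begin{lemma}[Superadditivity]\label{lem:super}
Fix the schedules. If $S'\subseteq S$, then every device pending in round $t$ of the execution on $S'$ is pending in round $t$ of the execution on $S$. Consequently, if $S_1,\ldots,S_k$ are disjoint subsets of $S$, then $N_t(S)\ge\sum_{j=1}^kN_t(S_j)$.
\end{lemma}
\begin{proof}
We use induction on $t$. No device is pending in round $0$. Let $v$ be pending in round $t+1$ of the execution on $S'$. If $v$ woke up in round $t$, the claim is clear. Otherwise $v$ is pending in round $t$ of both executions, and we must show that it does not succeed in round $t$ on $S$. If $t$ is in its schedule, then $v$ collides with some device $u$ on $S'$. By induction $u$ is also pending in round $t$ on $S$, so the collision occurs there as well.

It follows that each transmitter in round $t$ on some $S_j$ is a transmitter in round $t$ on $S$. Disjoint sets of rounds wake up disjoint sets of devices, which gives the inequality.
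\end{proof}

\subsection{The Wake-up Patterns}

\paragraph{Blocks and prefixes.}
For each \emph{level} $0\le a\le2^K$, partition $[0,H)$ into consecutive \emph{level-$a$ blocks} of $b2^a$ rounds. Let $Q_a(t)$ be the level-$a$ block containing $t$.

Let $w(a)$ be the number of ones in the binary expansion of $a$. A \emph{prefix} of $a$ is a number obtained by replacing some number of its lowest binary digits, possibly none, with zeros. When a level $1\le\ell<2^K$ is under discussion, we write
\[
m=w(\ell),\qquad \ell=2^{h_0}+\cdots+2^{h_{m-1}}\ \text{ with }\ h_0>\cdots>h_{m-1},\qquad a_i=\sum_{j<i}2^{h_j}.
\]
Thus $0=a_0<a_1<\cdots<a_m=\ell$ are the prefixes of $\ell$, and $w(a_i)=i$. For example, the prefixes of $13$ are $0,8,12,13$.

\paragraph{Random marks.}
For each $1\le a<2^K$, we \emph{mark} each level-$a$ block with probability $1/(w(a)+1)$. The marks are independent of each other and of the schedules. For $0\le a<2^K$, define
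\[
U_a=\{s\in[0,H)\ :\ Q_{a'}(s)\text{ is unmarked for every nonzero prefix $a'$ of $a$}\}.
\]
Then $U_0=[0,H)$, and $U_a\subseteq U_{a'}$ whenever $a'$ is a prefix of $a$. These sets are a variant of Mandelbrot's fractal percolation~\cite{Man74}.

For $1\le\ell<2^K$, let $W_\ell=U_{a_{m-1}}$. That is, $W_\ell$ is what remains after deleting the marked blocks of levels $a_1,\ldots,a_{m-1}$. Each round $s$ satisfies
\[
\Pr[s\in W_\ell]=\prod_{j=1}^{m-1}\frac{j}{j+1}=\frac1m.
\]
Our hard instances are the executions on $W_\ell\cap Q$, where $Q$ is a level-$\ell$ block. We first show that their sizes are concentrated.

\begin{lemma}[Number of wake-up rounds]\label{lem:var}
Let $1\le\ell<2^K$ and $T=b2^\ell$. For every nonempty interval $J\subseteq[0,H)$, the variable $X=|W_\ell\cap J|$ satisfies
\[
\E[X]=\frac{|J|}{m}\qquad\text{and}\qquad\Var[X]\le\frac{8T}{m|J|}\cdot\E[X]^2 .
\]
\end{lemma}
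\begin{proof}
The expectation follows from $\Pr[s\in W_\ell]=1/m$. For $s,s'\in J$, let $j_0$ be the least $j\in\{1,\ldots,m-1\}$ with $Q_{a_j}(s)=Q_{a_j}(s')$, or $j_0=m$ if there is none. The two rounds share their level-$a_j$ block for exactly those $j\in\{1,\ldots,m-1\}$ with $j\ge j_0$, so
\[
m^2\Pr[s,s'\in W_\ell]=\prod_{j=j_0}^{m-1}\frac{j+1}{j}=\frac{m}{j_0}=1+\sum_{j=j_0}^{m-1}\frac{m}{j(j+1)} .
\]
Since $\ell-a_j\ge m-j$, the fraction of pairs $(s,s')\in J^2$ sharing a level-$a_j$ block is at most $b2^{a_j}/|J|\le2^{-(m-j)}T/|J|$. Averaging over all pairs gives
\[
\frac{\Var[X]}{\E[X]^2}\le\frac{T}{|J|}\sum_{j=1}^{m-1}2^{-(m-j)}\frac{m}{j(j+1)} .
\]
For $d=m-j\ge1$ we have $m\le j(d+1)$ and $m\le(j+1)d$, so $m/(j(j+1))\le d(d+1)/m$. The lemma follows from $\sum_{d\ge1}d(d+1)2^{-d}=8$.
\end{proof}

\subsection{Counting Successful Transmissions}

The next lemma is the core of the lower bound. Its right-hand side does not depend on $R$.

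\begin{lemma}[A round serves few patterns]\label{lem:key}
For every round $t\in[0,H)$,
\[
\sum_{\ell=1}^{2^K-1}w(\ell)\cdot\Pr\bigl[N_t(W_\ell\cap Q_\ell(t))=1\bigr]\le2\cdot2^K .
\]
\end{lemma}
\begin{proof}
Fix the schedules and the marks of all blocks that do not contain $t$. It suffices to prove the inequality over the remaining randomness, namely the marks of the blocks $Q_a(t)$.

\paragraph{Silent intervals.}
A \emph{dyadic interval} is a set of levels of the form $[q2^h,(q+1)2^h)\subseteq[0,2^K)$, for integers $q,h\ge0$. For a dyadic interval $I=[a,a')$, define the set of rounds
\[
V(I)=\begin{cases}
U_a\cap\bigl(Q_{a'}(t)\setminus Q_a(t)\bigr)&\text{if }a\ge1,\\
Q_{a'}(t)&\text{if }a=0.
\end{cases}
\]
If $s\notin Q_a(t)$, then no block of level at most $a$ contains both $s$ and $t$. So $V(I)$ is determined by the marks that we have fixed. We call $I$ \emph{silent} if $N_t(V(I))=0$. This property, too, is independent of the remaining randomness.

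If $I'\subseteq I$ are dyadic, then the left endpoint of $I$ is a prefix of the left endpoint of $I'$. Together with the nesting of the blocks around $t$, this gives $V(I')\subseteq V(I)$. By Lemma~\ref{lem:super}, every dyadic subinterval of a silent interval is silent. Any two dyadic intervals are nested or disjoint, so the maximal silent intervals are disjoint, and
\begin{equation}\label{eq:maximal}
\sum_{I\text{ maximal silent}}|I|\le2^K .
\end{equation}

\paragraph{The pattern seen from round $t$.}
Consider one level $\ell$. For $0\le i<m$, let
\[
L_i=[a_i,\,a_i+2^{h_i})=[a_i,a_{i+1})\qquad\text{and}\qquad P_i=[a_i,\,a_i+2^{h_i+1}).
\]
Since $a_i$ is a multiple of $2^{h_i+1}$, both intervals are dyadic. The lower half of $P_i$ is $L_i$, and the upper half contains $\ell$.

Let $i^\ast$ be the largest $i\in\{1,\ldots,m-1\}$ such that $Q_{a_i}(t)$ is marked, or $i^\ast=0$ if there is none. For $0\le i<m$,
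\[
\Pr[i^\ast\le i]=\prod_{j=i+1}^{m-1}\frac{j}{j+1}=\frac{i+1}{m},
\]
so $i^\ast$ is uniform on $\{0,\ldots,m-1\}$. We claim that whenever $i^\ast=i$,
\begin{equation}\label{eq:sandwich}
V(L_i)\cup V(L_{i+1})\cup\cdots\cup V(L_{m-1})\ \subseteq\ W_\ell\cap Q_\ell(t)\ \subseteq\ V(P_i),
\end{equation}
and that the sets on the left are disjoint.

For disjointness, note that $V(L_j)$ lies inside $Q_{a_{j+1}}(t)$, while $V(L_{j'})$ avoids this block for every $j'>j$. For the first inclusion, take $s\in V(L_j)$ with $j\ge i$. Then $s\in U_{a_j}$, so its blocks of levels $a_1,\ldots,a_j$ are unmarked. Also $s\in Q_{a_{j+1}}(t)\subseteq Q_\ell(t)$, so its blocks of levels $a_{j+1},\ldots,a_{m-1}$ are those of $t$. These are unmarked because $j+1>i^\ast$. Hence $s\in W_\ell$. The second inclusion follows from three facts: $W_\ell\subseteq U_{a_i}$; the right endpoint of $P_i$ exceeds $\ell$; and if $i\ge1$, then $Q_{a_i}(t)$ is marked and therefore disjoint from $W_\ell$.

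\paragraph{Useful indices.}
Call an index $i\in\{0,\ldots,m-1\}$ \emph{useful for $\ell$} if $P_i$ is not silent and at most one of $L_i,\ldots,L_{m-1}$ is not silent. By~\eqref{eq:sandwich} and Lemma~\ref{lem:super}, the event $N_t(W_\ell\cap Q_\ell(t))=1$ implies that $i^\ast$ is useful. The set of useful indices is fixed and $i^\ast$ is uniform, so
\[
w(\ell)\cdot\Pr\bigl[N_t(W_\ell\cap Q_\ell(t))=1\bigr]\le|\{i\ :\ i\text{ is useful for }\ell\}| .
\]
It remains to count the pairs $(\ell,i)$ such that $i$ is useful for $\ell$. There are two kinds.
\begin{itemize}
\item Suppose that $L_i$ is not silent. Then $L_{i+1},\ldots,L_{m-1}$ are all silent, so $i$ is the last index whose interval is not silent. Each $\ell$ has at most one such index, which gives at most $2^K$ pairs.
\item Suppose that $L_i$ is silent. Every larger dyadic interval containing $L_i$ contains $P_i$ and so is not silent. Thus $L_i$ is a maximal silent interval. A given interval $I$ equals $L_i$ for at most $|I|$ pairs $(\ell,i)$, because $\ell$ must be one of the $|I|$ levels immediately above $I$, and then $i$ is determined. By~\eqref{eq:maximal}, this gives at most $2^K$ pairs.\qedhere
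\end{itemize}
\end{proof}

\subsection{Latency and Backlog}\label{sect:consequences}

Given $0<\delta<1$, we now choose the parameters so that
\begin{equation}\label{eq:params}
\epsilon=\frac1{\lceil5/\delta\rceil},\qquad R=\frac4{\epsilon^4},\qquad K\ge K_0=\frac{8R}{\epsilon},\qquad b\text{ is a multiple of }\frac1\epsilon .
\end{equation}
Note that $K_0=32/\epsilon^5\ge160/\epsilon^2$.

Let $Q$ be a level-$\ell$ block and $T=b2^\ell$. In the execution on $W_\ell\cap Q$, a device is \emph{early} if it wakes up in the first $\epsilon T$ rounds of $Q$. For a given choice of the marks, we call $Q$ \emph{congested} if this execution has the following properties.
\begin{enumerate}
\item[(a)] It has at most $8RT/K$ devices.
\item[(b)] The number $D$ of early devices is at least $T/K$.
\item[(c)] The expected number of successes during $Q$, over the random schedules, is at most $\epsilon D$.
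\end{enumerate}

\begin{lemma}[Most blocks are congested]\label{lem:congested}
Assume~\eqref{eq:params}. For at least $(1-2\epsilon)2^K$ levels $\ell\in[1,2^K)$, there is a choice of the marks for which at least a $1-2\epsilon$ fraction of the level-$\ell$ blocks are congested.
\end{lemma}
\begin{proof}
Let $q_\ell=\frac1H\sum_{t=0}^{H-1}\Pr[N_t(W_\ell\cap Q_\ell(t))=1]$. By Lemma~\ref{lem:key}, $\sum_\ell w(\ell)q_\ell\le2\cdot2^K$, so at most $\epsilon2^K$ levels have $w(\ell)q_\ell>2/\epsilon$. For uniform $\ell\in[0,2^K)$, the number $w(\ell)$ has mean $K/2$ and variance $K/4$. By Chebyshev's inequality, at most a $4/K\le\epsilon$ fraction of the levels have $w(\ell)<K/4$, and these include $\ell=0$.

Fix any of the remaining levels $\ell$, so that $K/4\le m\le K$ and $q_\ell\le2/(\epsilon m)$. Choose the marks at random, and choose a level-$\ell$ block $Q$ uniformly and independently. Let $J$ consist of the first $\epsilon T$ rounds of $Q$, and let $Z$ be the number of successes during $Q$ in the execution on $W_\ell\cap Q$. Then $\E[Z]=q_\ell T\le2T/(\epsilon m)$. Consider the events
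\[
|W_\ell\cap Q|\le\frac{2T}{m},\qquad|W_\ell\cap J|\ge\frac{\epsilon T}{2m},\qquad\E[Z\mid Q,\text{marks}]\le\frac{2T}{\epsilon^2m}.
\]
By Lemma~\ref{lem:var} and Chebyshev's inequality, the first two fail with probability at most $8/m$ and $32/(\epsilon m)$, respectively. The sum of these is at most $160/(\epsilon K)\le\epsilon$. By Markov's inequality, the third fails with probability at most $\epsilon$.

The first event implies~(a). The second gives $D\ge R\epsilon T/(2m)=2T/(\epsilon^3m)$, which implies~(b) and, together with the third, implies~(c). So $Q$ is congested with probability at least $1-2\epsilon$, and some choice of the marks attains this fraction.
\end{proof}

One congested block suffices for the latency lower bound.

\thmlb*

\begin{proof}
Use the parameters~\eqref{eq:params}, and let $b$ be the largest multiple of $1/\epsilon$ that is at most $Kn_0/(8R)$. Since $Kn_0/(8R)\ge1/\epsilon$, we have $b\ge Kn_0/(16R)$.

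Let $\ell$ be one of the at least $(1-2\epsilon)2^K\ge(1-\delta)2^K$ levels from Lemma~\ref{lem:congested}, and let $2^\ell n_0\le n<2^{\ell+1}n_0$. Fix marks and a congested level-$\ell$ block $Q$. This choice depends on $\mathcal A$ but not on its random bits. By~(a), the execution on $W_\ell\cap Q$ has at most $8Rb2^\ell/K\le2^\ell n_0\le n$ devices. We wake up the remaining devices after $Q$ ends, which has no effect during $Q$.

By~(b) and~(c), some early device succeeds during $Q$ with probability at most $\epsilon\le\delta$. If it does not, then its latency exceeds
\[
(1-\epsilon)T\ge\frac{b2^\ell}{2}\ge\frac{K2^\ell n_0}{32R}>\frac{Kn}{64R}.
\]
The theorem follows with $c=1/(64R)$.
\end{proof}

For the backlog, we use all the congested blocks of one level together.

\thmbacklog*

\begin{proof}
Use the parameters~\eqref{eq:params} with $K=K_0$, and let $b$ be any multiple of $1/\epsilon$ larger than $2K/\delta$. This gives infinitely many values of $H$. Fix a level $\ell$ and marks as in Lemma~\ref{lem:congested}, and let $S$ be the union of $W_\ell\cap Q$ over all congested level-$\ell$ blocks $Q$. By~(a), the execution on $S$ has at most $8RH/K=\epsilon H$ devices.

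Let $Q$ be congested. By~(c) and Markov's inequality, with probability at least $1-2\epsilon$ the execution on $W_\ell\cap Q$ has at most $D/2$ successes during $Q$. In that case at least $D/2\ge T/(2K)>1/\delta$ devices are pending in each of the last $(1-\epsilon)T$ rounds of $Q$. By Lemma~\ref{lem:super}, they are also pending in the execution on $S$.

A round with backlog at most $1/\delta$ therefore lies in a block that is not congested, in a congested block where this event fails, or in the first $\epsilon T$ rounds of a block. The expected fraction of such rounds is at most $2\epsilon+2\epsilon+\epsilon\le\delta$.
\end{proof}

\paragraph{Potential functions.}
In~\cite{CCD26}, utilization at rate $\rho>0$ means that there is a potential $\Phi$ with three properties: each wake-up raises $\Phi$ by at most $1/\rho$; a round lowers $\Phi$ by more than $1$ in expectation when $\Phi$ is above a constant threshold; and the backlog is at most a constant $C$ when $\Phi$ is below the threshold. We make two further conditions explicit. First, $\Phi$ is nonnegative and starts from a fixed value $\Phi_0$. Second, apart from wake-ups, a round raises $\Phi$ by at most a constant $C'$ in expectation.

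Summing the expected changes of $\Phi$ under the pattern of Theorem~\ref{thm:backlog}, with $\delta\le1/C$, gives
\[
0\le\Phi_0+\delta H/\rho-(1-\delta)H+C'\delta H .
\]
This is false for small $\delta$ and large $H$, so no algorithm has such a potential for any $\rho>0$.

\section{An \texorpdfstring{$O(n\log\log n)$}{O(n log log n)}-latency Algorithm}\label{sect:ub}

In this section we prove Theorem~\ref{thm:ub}.

\paragraph{The algorithm.}
For a round $t=\sum_{i\ge0}t_i2^i$ written in binary, let
\[
\rev(t)=\sum_{i\ge0}t_i2^{-i-1}\in[0,1)\qquad\text{and}\qquad y(t)=4\rev(t)-2 .
\]
For $z\ge n_0$ and $y\in[-2,2]$, let
\[
g(z)=\log(4z/n_0)\ge2\qquad\text{and}\qquad f(z,y)=g(z)^y/z .
\]
The \emph{shifted age} of a device is its age plus $n_0$. In round $t$, each pending device of shifted age $z$ transmits independently with probability $\min\{1,f(z,y(t))\}$.

\paragraph{Basic estimates.}
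For the analysis, fix an integer $k\ge n_0$ and an adaptive adversary that wakes up at most $k$ devices. Let $\lambda=g(k)\ge2$. The algorithm does not know $k$.

\begin{lemma}[Transmission probabilities]\label{lem:f}
The following hold for all $z\ge n_0$ and $y\in[-2,2]$.
\begin{enumerate}
\item[(i)] If $z\le z'\le2z$, then $\frac29f(z,y)\le f(z',y)\le\frac94f(z,y)$.
\item[(ii)] If $g(z)>8\lambda$, then $f(z,y)\le1/(64k)$.
\item[(iii)] $\sum_{j=n_0+1}^{\infty}f(j,-2)\le1$.
\end{enumerate}
\end{lemma}
\begin{proof}
For~(i), we have $g(z)\le g(z')\le g(z)+1\le\frac32g(z)$. So $(g(z')/g(z))^y$ lies between $4/9$ and $9/4$, while $z/z'$ lies between $1/2$ and $1$.

For~(ii), write $x=g(z)>8\lambda\ge16$. Since $k/z=2^{\lambda-x}$, we get $kf(z,y)\le x^22^{-7x/8}$. This expression is decreasing for $x\ge16$ and equals $1/64$ at $x=16$.

For~(iii), the terms with $2^in_0<j\le2^{i+1}n_0$ sum to at most $(i+2)^{-2}$, and $\sum_{i\ge0}(i+2)^{-2}<1$.
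\end{proof}

\subsection{Frames and Trials}

Let $F$ be the smallest power of two that is at least $4\log(8\lambda)$, so $16\le F\le32\log\lambda$. A \emph{frame} is an interval of rounds $[qF,(q+1)F)$. For $0\le r<F$ we have $\rev(qF+r)=\rev(r)+\rev(q)/F$, and $\rev(r)$ ranges over all multiples of $1/F$ in $[0,1)$. Hence, for every real $y^\ast\in[-2,2]$, each frame contains a round $t$ with
\begin{equation}\label{eq:net}
|y(t)-y^\ast|\le\frac4F\le\frac1{\log(8\lambda)}\le\frac14 .
\end{equation}

A frame is \emph{settled} if no device woke up in the preceding frame. Consider a settled frame. Let $A$ be the set of devices pending in its first round, and let $z_v$ be the shifted age of $v\in A$ in that round. Since $z_v\ge F$, the shifted age of $v$ stays between $z_v$ and $2z_v$ throughout the frame. Call $v$ \emph{young} if $g(z_v)\le8\lambda$, and let
\[
\sigma(y)=\sum_{v\in A\text{ young}}f(z_v,y).
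\]
The function $\sigma$ is continuous and nondecreasing, so a settled frame has exactly one of three types. For two of the types we designate a round of the frame, using~\eqref{eq:net}.
\begin{description}
\item[Heavy:] $\sigma(-2)>1/16$.
\item[Light:] $\sigma(2)<1/16$. We designate the first round $t$ with $y(t)\ge7/4$.
\item[Balanced:] $\sigma(y^\ast)=1/16$ for some $y^\ast\in[-2,2]$. We designate the first round $t$ satisfying~\eqref{eq:net}.
\end{description}
A designated round is a \emph{trial} if no wake-up and no success occurs earlier in its frame. The set of pending devices in a trial is exactly $A$. Whether a round is a light trial, a balanced trial, or neither is determined before the coins of that round are tossed.

\begin{lemma}[Success probability of a trial]\label{lem:trial}
Condition on the history before round $t$. If $t$ is a balanced trial, then some device succeeds in it with probability at least $1/288$. If $t$ is a light trial, then each pending device of shifted age $z$ succeeds in it with probability at least $g(z)^{7/4}/(2z)$.
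\end{lemma}
\begin{proof}
For $v\in A$, let $p_v=f(z'_v,y(t))$, where $z'_v$ is the shifted age of $v$ in round $t$. We show below that $\sum_{v\in A}p_v\le1/2$ in both cases. Then $p_v$ is the transmission probability of $v$, and by a union bound over the other devices, $v$ succeeds with probability at least $p_v/2$. By Lemma~\ref{lem:f}(ii), the devices that are not young contribute at most $1/64$ to the sum.

In a balanced trial, \eqref{eq:net} gives $g(z_v)^{|y(t)-y^\ast|}\le2$ for every young $v$. With Lemma~\ref{lem:f}(i), this yields $\frac19f(z_v,y^\ast)\le p_v\le\frac92f(z_v,y^\ast)$. Hence
\[
\frac1{144}\le\sum_{v\in A}p_v\le\frac9{32}+\frac1{64}<\frac12 .
\]
Successes of different devices are disjoint events, so one of them occurs with probability at least $1/288$.

In a light trial, Lemma~\ref{lem:f}(i) gives $\sum_{v\in A}p_v\le\frac94\sigma(2)+\frac1{64}<\frac12$, and $y(t)\ge7/4$ gives $p_v\ge g(z'_v)^{7/4}/z'_v$.
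\end{proof}

\begin{lemma}[Almost all frames contain a light trial]\label{lem:light}
With probability at least $1-e^{-k}$, at most $1171k$ frames of the entire execution contain no light trial.
\end{lemma}
\begin{proof}
At most $k$ frames are not settled. A device has different shifted ages at the starts of different frames, so by Lemma~\ref{lem:f}(iii) the sum of $\sigma(-2)$ over all settled frames is at most $k$. Hence at most $16k$ frames are heavy. There are at most $k$ wake-ups and at most $k$ successes, so at most $2k$ designated rounds are not trials.

Every other frame without a light trial contains a balanced trial. Count the successes in the first $1152k$ balanced trials, completing the sequence with independent coins of bias $1/288$ if there are fewer trials. By Lemma~\ref{lem:trial}, this count stochastically dominates a binomial variable with mean $4k$. By a Chernoff bound, it is at most $k$ with probability at most $e^{-9k/8}$. The execution has at most $k$ successes, so with probability at least $1-e^{-k}$ it has fewer than $1152k$ balanced trials. The four bounds add up to $1171k$.
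\end{proof}

\subsection{Latency}

Since the adversary is adaptive, we name the devices by the order in which they wake up. A device that is never woken up has latency zero.

\begin{lemma}[Tail bound]\label{lem:tail}
There are absolute constants $C,c>0$ such that each device has latency greater than $Ck\log\lambda$ with probability at most $2\exp(-c\lambda^{3/2})$.
\end{lemma}
\begin{proof}
Let $T=1202kF=O(k\log\lambda)$. Suppose that device $u$ wakes up in round $s$, and consider the first $1200k$ frames that start after round $s+k$. They end by round $s+k+(1200k+1)F\le s+T$. During these frames, the shifted age $z$ of $u$ satisfies $k\le z\le T+n_0\le2T$, so $g(z)\ge\lambda$.

By Lemma~\ref{lem:trial}, if $u$ is pending in a light trial of one of these frames, then it succeeds there with conditional probability at least $\lambda^{7/4}/(4T)$. Hence the probability that these frames contain at least $k$ light trials and $u$ is still pending after the first $k$ of them is at most
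\[
\exp\left(-\frac{k\lambda^{7/4}}{4T}\right)=\exp\left(-\frac{\lambda^{7/4}}{4808F}\right)=\exp\bigl(-\Omega(\lambda^{3/2})\bigr),
\]
where we use $F\le32\log\lambda=O(\lambda^{1/4})$. By Lemma~\ref{lem:light}, the probability that they contain fewer than $k$ light trials is at most $e^{-k}$. This is also $\exp(-\Omega(\lambda^{3/2}))$, because $k\ge k/n_0=2^\lambda/4$. Outside these two events, the latency of $u$ is at most $T$.
\end{proof}

\thmub*

\begin{proof}
Let $\lambda_0=\log(4n/n_0)\ge2$. The adversary wakes up at most $2^in$ devices for every $i\ge0$, so Lemma~\ref{lem:tail} applies with $k=2^in$ and $\lambda=\lambda_0+i$. It shows that the latency of a device exceeds $T_i=C2^in\log(\lambda_0+i)$ with probability at most $2\exp(-ci^{3/2})$. Since $\lambda_0+i\le\lambda_0^{i+1}$, we have $T_i\le(i+1)2^iT_0$. The expected latency is therefore at most
\[
T_0+\sum_{i\ge0}T_{i+1}\cdot2e^{-ci^{3/2}}\le T_0\Bigl(1+\sum_{i\ge0}(i+2)2^{i+2}e^{-ci^{3/2}}\Bigr)=O(T_0)=O\bigl(n\log\log(4n/n_0)\bigr).
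\]
For $n_0=1$, apply Lemma~\ref{lem:tail} with $k=n$ and take a union bound over the devices. Some device has latency greater than $Cn\log\log(4n)$ with probability at most $2n\exp(-c\log^{3/2}n)=n^{-\omega(1)}$.
\end{proof}

\end{document}
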